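\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\car}{\curvearrowright}
\newcommand{\Ufin}{\mathcal U_{\mathrm{fin}}}
\newcommand{\V}{\mathcal V}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Bernoulli actions detect cocycle superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-amenable countable group $\Gamma$ admits a $\Ufin$-cocycle superrigid free ergodic probability measure preserving action if and only if all Bernoulli actions of $\Gamma$ are $\Ufin$-cocycle superrigid. More precisely, if one Bernoulli action of $\Gamma$ is not superrigid, then every ergodic action of $\Gamma$ carries a cocycle which descends to no factor, apart from finite-to-one factors. In particular, a group with positive first $\ell^2$-Betti number has no $\Ufin$-cocycle superrigid free ergodic action, and the existence of such an action is a measure equivalence invariant.
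\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Introduction.}
Let $\Gamma\car (Z,\zeta)$ be a probability measure preserving (pmp) action of a countable group and let $\V$ be a Polish group. A {\it cocycle} is a measurable map $w:\Gamma\times Z\to\V$ such that $w(gh,z)=w(g,hz)w(h,z)$ for all $g,h\in\Gamma$ and almost every (a.e.) $z\in Z$. Two cocycles $w,w'$ are {\it cohomologous} if there is a measurable map $U:Z\to\V$ such that
\begin{equation}\label{coh}
w'(g,z)=U(gz)w(g,z)U(z)^{-1}\quad\text{for all } g\in\Gamma \text{ and a.e. } z\in Z.
\end{equation}
A cocycle {\it untwists} if it is cohomologous to a homomorphism $\Gamma\to\V$. Following Popa \cite{Po05}, let $\Ufin$ be the class of closed subgroups of unitary groups of separable II$_1$ factors. It contains all countable groups and all compact metrizable groups. The action is {\it $\Ufin$-cocycle superrigid} if every cocycle with values in a group from $\Ufin$ untwists.

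Popa discovered that the Bernoulli actions $\Gamma\car (X_0,\mu_0)^\Gamma$ are $\Ufin$-cocycle superrigid when $\Gamma$ is an infinite property (T) group \cite{Po05} or a non-amenable product of two infinite groups \cite{Po06}. These theorems are one half of the proofs of W$^*$-superrigidity in \cite{Io10,IPV10}. They were later extended to groups with L$^2$-rigid von Neumann algebra \cite{PS09}, to non-amenable inner amenable groups \cite{TD14} and to non-amenable groups which are measure equivalent to products \cite{Dr17,BTD18}. Superrigidity theorems are also known for many other actions, such as Gaussian, coinduced and profinite ones \cite{Fu06,PS09,Dr15,Io08}.

This leads to a basic problem, going back to \cite{Po05,Po06}: which groups have cocycle superrigid actions? There are two natural classes to consider:
\begin{itemize}
\item the class $\mathcal{CS}$ of infinite groups all of whose Bernoulli actions are $\Ufin$-cocycle superrigid;
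\item the a priori larger class $\mathcal{CS}_0$ of infinite groups which have at least one $\Ufin$-cocycle superrigid free ergodic pmp action.
\end{itemize}
By the Ornstein-Weiss theorem \cite{OW80}, neither class contains an amenable group. For non-amenable groups, the main known obstruction is the following.

{\bf Theorem} (Peterson and Sinclair, \cite[Corollary 0.2]{PS09}). If $\beta_1^{(2)}(\Gamma)>0$, then the Bernoulli action of $\Gamma$ with diffuse base is not $\Ufin$-cocycle superrigid.

The proof exponentiates an $\ell^2$-cocycle on the Gaussian space of the regular representation. It therefore concerns $\mathcal{CS}$ and not $\mathcal{CS}_0$. Indeed, a general action has no Bernoulli factor from which cocycles could be pulled back, and its Koopman representation can be disjoint from the regular one. In this paper we show that the two classes are nevertheless equal. So every obstruction to the superrigidity of Bernoulli actions is an obstruction for all free ergodic actions.

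\subsection{Statement of the main results.}
We start with a relative form of untwisting.

\begin{definition}
Let $p:(Z,\zeta)\to (Z_0,\zeta_0)$ be a factor map between pmp actions of $\Gamma$. A cocycle $w:\Gamma\times Z\to\V$ {\it descends} to $Z_0$ if it is cohomologous to $(g,z)\mapsto w_0(g,p(z))$ for some cocycle $w_0:\Gamma\times Z_0\to\V$. We call $p$ {\it finite-to-one} if almost all conditional measures of $\zeta$ over $Z_0$ have finite support.
\end{definition}

Thus a cocycle untwists exactly when it descends to the one point factor.

\begin{main}\label{A}
Let $\Gamma$ be a non-amenable countable group. The following are equivalent:
\begin{enumerate}
\item Every Bernoulli action of $\Gamma$ is $\Ufin$-cocycle superrigid.
\item Some Bernoulli action of $\Gamma$ with non-trivial base is $\Ufin$-cocycle superrigid.
\item Some free ergodic pmp action of $\Gamma$ is $\Ufin$-cocycle superrigid.
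\item There is an ergodic pmp action $\Gamma\car Z$ such that every cocycle for it with values in a group from $\Ufin$ descends along some factor map $Z\to Z_0$ which is not finite-to-one.
\end{enumerate}
In particular, $\mathcal{CS}=\mathcal{CS}_0$.
\end{main}

In (4) the action need not be free and the factor may depend on the cocycle. So (4) covers the situation, familiar from profinite actions, in which cocycles only descend to finite factors. The equivalence of (1) and (2) says that superrigidity does not depend on the base, which may for instance have two points.

Theorem \ref{A} follows from the next result. It shows that outside the class $\mathcal{CS}$ superrigidity fails in the strongest way: a single cocycle remembers the whole action. Recall that a group is {\it icc} if all its non-trivial conjugacy classes are infinite.

\begin{main}\label{B}
Let $\Gamma$ be a non-amenable countable group which has a Bernoulli action that is not $\Ufin$-cocycle superrigid. Then there is a group $\mathcal W\in\Ufin$ such that every ergodic pmp action $\Gamma\car Z$ admits a cocycle $\Gamma\times Z\to\mathcal W$ with the following property. If it descends along a factor map $p:Z\to Z_0$, then $p$ is finite-to-one. If moreover $\Gamma$ is icc, then $p$ is an isomorphism.
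\end{main}

\begin{example}
Finite-to-one factors cannot be excluded in general. The group $\Gamma=\mathbb F_2\times\mathbb Z/2\mathbb Z$ has $\beta_1^{(2)}(\Gamma)=1/2$, so Theorem \ref{B} applies to it. A cocycle for the action $\Gamma\car\Gamma/\mathbb F_2$ is determined up to cohomology by a homomorphism defined on $\mathbb F_2$. Every such homomorphism extends to $\Gamma$. Hence all cocycles for this two point action untwist.
\end{example}

Together with the theorem of Peterson and Sinclair, we obtain the following.

\begin{mcor}\label{C}
Let $\Gamma$ be a countable group with $\beta_1^{(2)}(\Gamma)>0$. Then no ergodic pmp action of $\Gamma$ on a non-atomic space is $\Ufin$-cocycle superrigid. Moreover, every such action has a cocycle with values in a group from $\Ufin$ which descends to no finite factor.
\end{mcor}

In the opposite direction, Theorem \ref{A} allows us to apply results about Bernoulli actions, namely those of Bowen and Tucker-Drob \cite{BTD18} and of Zhao \cite{Zh26}, to any group with one superrigid action. Recall that a free ergodic pmp action $\Gamma\car X$ is {\it W$^*$-superrigid} if it is conjugate to every free ergodic pmp action $\Lambda\car Y$ with $L^\infty(Y)\rtimes\Lambda\cong L^\infty(X)\rtimes\Gamma$.

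\begin{mcor}\label{D}
Let $\Gamma$ be a non-amenable countable group which has a $\Ufin$-cocycle superrigid free ergodic pmp action. Then every group $\Lambda$ measure equivalent to $\Gamma$ has such an action. If $\Lambda$ is icc, then all its Bernoulli actions with non-trivial base are W$^*$-superrigid.
\end{mcor}

Our main tool is a zero-one law for individual cocycles. To state it we need some terminology.

\begin{definition}\label{negligible}
Let $\Gamma\car (X,\mu)=(X_0,\mu_0)^\Gamma$ be a Bernoulli action, given by $(gx)_h=x_{g^{-1}h}$. For $x,y\in X$ and $R\subset\Gamma$, let $[x,y]_R\in X$ be the point which agrees with $y$ on $R$ and with $x$ on $\Gamma\setminus R$.

An {\it invariant random set} over a pmp action $\Gamma\car(\Omega,\nu)$ is a measurable map $R:\Omega\to 2^\Gamma$ with $R(g\omega)=gR(\omega)$. Its {\it density} is $d(R)=\nu(\{\omega\,|\,e\in R(\omega)\})$. We call $R$ {\it negligible} for a cocycle $w:\Gamma\times X\to\V$ if
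$$
w(g,x)\quad\text{and}\quad w(g,[x,y]_{R(\omega)})
$$
are cohomologous as cocycles for the diagonal action on $(\Omega\times X\times X,\nu\times\mu\times\mu)$.
\end{definition}

In other words, resampling the coordinates in $R$ does not change the cohomology class of $w$.

\begin{main}\label{E}
Let $\Gamma\car X$ be a Bernoulli action of a non-amenable countable group and let $w:\Gamma\times X\to\V$ be a cocycle with $\V\in\Ufin$. If some invariant random set of positive density is negligible for $w$, then $w$ untwists.
\end{main}

The case $R=\Gamma$, with $\Omega$ a point, is an instance of Popa's untwisting criterion \cite[Theorem 3.1]{Po05}. The point of Theorem \ref{E} is that $R$ can be arbitrarily sparse and that nothing is assumed about $\Gamma\car\Omega$.

\begin{remark}
The group $\mathcal W$ in Theorem \ref{B} is uncountable. We do not prove the analogue of Theorem \ref{A} in which only countable target groups are allowed. See Remark \ref{fixed} for what our argument gives for a fixed target.
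\end{remark}

\subsection{Comments on the proof of Theorem \ref{B}}
Let $w$ be a cocycle for a Bernoulli action $\Gamma\car X$ and let $\Gamma\car Z$ be any pmp action. A subset $A\subset Z$ defines the invariant random set $M_A(z)=\{g\in\Gamma\,|\,g^{-1}z\in A\}$. We use it to switch between two independent samples $x,y\in X$, and consider the cocycle $w(g,[x,y]_{M_A(z)})$ on $Z\times X\times X$. We then move the variables $x,y$ into the target group, using the crossed product $L^\infty(X\times X)\rtimes\Gamma$. This gives a cocycle for $\Gamma\car Z$ alone. Placing an auxiliary action in the target algebra is a known technique. It is the form taken, for cocycles, by the amplified homomorphisms $cu_g\mapsto w_gu_g\otimes cu_g$ used in \cite[Section 4]{Dr17} to transfer rigidity through a measure equivalence.

If the new cocycle descends to a factor, we compare two points $z,z'$ of the same fiber and find that $M_A(z)\triangle M_A(z')$ is negligible for $w$. It then remains to prove Theorem \ref{E}.

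When $R$ is a Bernoulli percolation, resampling along $R$ is the tensor length deformation of \cite{Io06,IPV10}. Our sets come from an arbitrary action, so they may have zero entropy, and the usual malleability arguments are not available. Independent copies of $R$ do cover $\Gamma$, but infinitely many of them may be needed, and a limit of cohomologous cocycles need not be cohomologous to them. The main step, Lemma \ref{small}, removes this difficulty. It shows that if resampling a sparse set can be undone by some map $U$ as in \eqref{coh}, then it can be undone by a map close to $1$, with an estimate that does not depend on $\Omega$. The proof uses Popa's spectral gap principle \cite{Po06}, applied only to the fresh sample. It follows that negligible sets are closed under countable unions.

\section{Preliminaries}

\subsection{Terminology.}
All probability spaces are standard and all identities between measurable maps are meant almost everywhere. Products of pmp actions carry the product measure and the diagonal action. We use the same symbol for a cocycle and for its pullback to an extension.

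Tracial von Neumann algebras $(N,\tau)$ are assumed to have separable predual, and we put $\|a\|_2=\tau(a^*a)^{1/2}$. The metric $\|u-v\|_2$ on the unitary group $\mathcal U(N)$ is complete and bi-invariant. Since $N$ embeds into the II$_1$ factor $N*L(\mathbb F_2)$, every closed subgroup of $\mathcal U(N)$ belongs to $\Ufin$. For a measurable map $F:Z\to L^2(N)$ we write $\|F\|_2=(\int\|F(z)\|_2^2\,d\zeta(z))^{1/2}$.

If \eqref{coh} holds, we say that $U$ {\it carries} $w$ to $w'$. If $U$ carries $w$ to $w'$ and $U'$ carries $w'$ to $w''$, then $U'U$ carries $w$ to $w''$, and $U^{-1}$ carries $w'$ to $w$.

\subsection{Spectral gap for Bernoulli extensions.}
Let $\Gamma$ be non-amenable and let $\lambda$ be its left regular representation. There are a finite set $S\subset\Gamma$ and $\kappa>0$ such that $\|\xi\|^2\le\kappa^2\sum_{s\in S}\|\lambda(s)\xi-\xi\|^2$ for all $\xi\in\ell^2(\Gamma)$. This inequality passes to multiples of $\lambda$ and to their subrepresentations. We fix $S$ and $\kappa$ for the rest of the paper. The following lemma is standard (see \cite{Po06}).

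\begin{lemma}\label{gap}
Let $\Gamma\car\Omega$ be a pmp action, let $\Gamma\car Y$ be a Bernoulli action and let $\alpha,\beta:\Gamma\times\Omega\to\mathcal U(N)$ be cocycles. Denote by $E_Y$ the operator of integration over $Y$.
\begin{enumerate}
\item For every $F\in L^2(\Omega\times Y;L^2(N))$ we have
$$
\|F-E_YF\|_2\le\kappa\sum_{s\in S}\|F(s\omega,sy)-\beta(s,\omega)F(\omega,y)\alpha(s,\omega)^{-1}\|_2.
$$
\item If $U:\Omega\times Y\to\mathcal U(N)$ carries $\alpha$ to $\beta$, then $U$ does not depend on $y\in Y$.
\end{enumerate}
\end{lemma}

{\it Proof.} The formula $(\pi(g)F)(g\omega)=\beta(g,\omega)F(\omega)\alpha(g,\omega)^{-1}$ defines a unitary representation of $\Gamma$ on $L^2(\Omega;L^2(N))$. Let $\rho$ be the Koopman representation on $L^2(Y)$ and let $\rho_0$ be its restriction to $L^2(Y)\ominus\mathbb C1$. The terms on the right hand side of (1) are the norms $\|(\pi\otimes\rho)(s)F-F\|_2$.

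Write $Y=Y_0^\Gamma$ and choose an orthonormal basis of $L^2(Y_0)$ containing $1$. Its finite tensor products, other than $1$, form an orthonormal basis of $L^2(Y)\ominus\mathbb C1$ which $\Gamma$ permutes with finite stabilizers. So $\rho_0$ is contained in a multiple of $\lambda$. By Fell's absorption principle, so is $\pi\otimes\rho_0$. Since $1-E_Y$ is the orthogonal projection onto the space of $\pi\otimes\rho_0$ and commutes with $\pi\otimes\rho$, we get (1). For $F=U$ as in (2), the right hand side of (1) is zero. \hfill$\blacksquare$

\subsection{Moving an action into the target group.}
Let $\Gamma\car T$ be a pmp action and let $\V\subset\mathcal U(N)$ be a closed subgroup. Denote by $\{u_g\}_{g\in\Gamma}$ the canonical unitaries of $L^\infty(T)\rtimes\Gamma$, so that $u_g^*fu_g=f(g\,\cdot)$. Let $L^0(T,\V)$ be the group of measurable maps $T\to\V$, and define
$$
\V_T=\{u_gf\,|\,g\in\Gamma,\ f\in L^0(T,\V)\}\subset\mathcal U(N\bar\otimes(L^\infty(T)\rtimes\Gamma)).
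$$
The subgroup $L^0(T,\V)$ is closed, and its distinct cosets in $\V_T$ are at distance $\sqrt2$ from each other. Hence $\V_T$ is closed, so $\V_T\in\Ufin$. The map $u_gf\mapsto g$ is a continuous homomorphism $\V_T\to\Gamma$.

Let $\Gamma\car (Z,\zeta)$ be another pmp action and let $c:\Gamma\times (Z\times T)\to\V$ be a cocycle. Define
$$
\hat c:\Gamma\times Z\to\V_T,\qquad \hat c(g,z)=u_g\,c(g,z,\cdot).
$$
This is a cocycle, because $\hat c(g,hz)\hat c(h,z)=u_{gh}\,c(g,hz,h\,\cdot)c(h,z,\cdot)=\hat c(gh,z)$.

For a factor map $p:Z\to Z_0$, write $\zeta=\int\zeta_{z_0}\,d\zeta_0(z_0)$ for the disintegration of $\zeta$. The relatively independent joining $\eta=\int\zeta_{z_0}\times\zeta_{z_0}\,d\zeta_0(z_0)$ is a $\Gamma$-invariant probability measure on $Z\times Z$. Both of its marginals are $\zeta$, and $p(z)=p(z')$ for $\eta$-a.e. $(z,z')$.

\begin{lemma}\label{absorb}
Assume that $\hat c$ descends to $Z_0$. Then there is a measurable map $k:Z\to\Gamma$ with the following properties.
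\begin{enumerate}
\item The map $\theta(z,z')=k(z')^{-1}k(z)$ satisfies $\theta(gz,gz')=g\theta(z,z')g^{-1}$ for all $g\in\Gamma$ and $\eta$-a.e. $(z,z')$.
\item The set $\Omega=\{(z,z')\,|\,k(z)=k(z')\}$ is $\Gamma$-invariant modulo $\eta$-null sets, and $\eta(\Omega)>0$. Equip it with the normalized restriction of $\eta$. Then $c(g,z,t)$ and $c(g,z',t)$ are cohomologous as cocycles for $\Gamma\car\Omega\times T$.
\item If $Z_0$ is a point and $k$ is constant, then $c$ descends to $T$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $\Phi:Z\to\V_T$ carry $\hat c$ to a cocycle which depends only on $p(z)$. Write $\Phi(z)=u_{k(z)}\varphi(z)$ with $k(z)\in\Gamma$ and $\varphi(z)\in L^0(T,\V)$. We view $\varphi$ as a measurable map $Z\times T\to\V$. Putting $\Psi(z,z')=\Phi(z')^{-1}\Phi(z)$, we get
\begin{equation}\label{Psi}
\hat c(g,z')=\Psi(gz,gz')\,\hat c(g,z)\,\Psi(z,z')^{-1}\quad\text{for $\eta$-a.e. }(z,z').
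\end{equation}
Applying the homomorphism $\V_T\to\Gamma$ to \eqref{Psi} gives (1). In particular $\Omega=\{\theta=e\}$ is invariant. Also $\eta(\Omega)=\int\sum_{h\in\Gamma}\zeta_{z_0}(k^{-1}(h))^2\,d\zeta_0(z_0)>0$.

On $\Omega$ we have $\Psi(z,z')=\varphi(z')^{-1}\varphi(z)$. After multiplying \eqref{Psi} on the left by $u_g^*$, we see that $(z,z',t)\mapsto\varphi(z',t)^{-1}\varphi(z,t)$ carries $c(g,z,t)$ to $c(g,z',t)$. This proves (2).

In the situation of (3), the map $\varphi=u_k^*\Phi$ also carries $\hat c$ to a homomorphism. This means that $\varphi(gz,gt)c(g,z,t)\varphi(z,t)^{-1}$ does not depend on $z$. \hfill$\blacksquare$

\section{Resampling along invariant random sets}\label{sectionres}

In this section we prove Theorem \ref{E}. Throughout, $\Gamma$ is non-amenable, $\Gamma\car(X,\mu)$ is a Bernoulli action, $\V\subset\mathcal U(N)$ is a closed subgroup and $w:\Gamma\times X\to\V$ is a cocycle. Negligible means negligible for $w$. Unless stated otherwise, all invariant random sets are over the same pmp action $\Gamma\car(\Omega,\nu)$.

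\begin{notation}
We write $[x,y]_R$ instead of $[x,y]_{R(\omega)}$. We have $g[x,y]_{R(\omega)}=[gx,gy]_{R(g\omega)}$, and exchanging $x$ and $y$ on a given set of coordinates preserves $\mu\times\mu$. Therefore
\begin{equation}\label{swap}
(\omega,x,y)\mapsto(\omega,[x,y]_R,[y,x]_R)
\end{equation}
is an equivariant measure preserving involution of $\Omega\times X^2$.

For an equivariant map $a$ from $\Omega\times X^2$ or $\Omega\times X^3$ to $X$, we denote the cocycle $w(g,a(\cdot))$ by $w_a$. Thus $R$ is negligible when some $U:\Omega\times X^2\to\V$ carries $w_x$ to $w_{[x,y]_R}$. Points of $\Omega\times X^3$ are written $(\omega,x,y,x')$.
\end{notation}

\begin{remark}\label{rules}
We will repeatedly use two observations.
\begin{itemize}
\item[(a)] Suppose that $U$ carries $w_x$ to $w_{[x,y]_R}$. Let $a,b:\Omega\times X^3\to X$ be equivariant maps such that $(\omega,a,b)$ has law $\nu\times\mu\times\mu$. Then $U(\omega,a,b)$ carries $w_a$ to $w_{[a,b]_R}$, and $\|U(\omega,a,b)-1\|_2=\|U-1\|_2$.
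\item[(b)] If a map on $\Omega\times X^3$ carries $w_x$ to $w_{[x,y]_R}$, then it does not depend on $x'$, by Lemma \ref{gap}(2). So in order to prove that $R$ is negligible we may work on $\Omega\times X^3$.
\end{itemize}
\end{remark}

\subsection{Subsets and finite unions}

\begin{lemma}\label{ideal}
\begin{enumerate}
\item If $R$ is negligible and $R'\subset R$ is an invariant random set, then $R'$ is negligible.
\item Let $R$ and $D$ be disjoint invariant random sets, and suppose that $V$ carries $w_x$ to $w_{[x,y]_D}$. Then the map $W=V(\omega,[x,y]_R,[x',y]_D)$ carries $w_{[x,y]_R}$ to $w_{[x,y]_{R\cup D}}$, and $\|W-1\|_2=\|V-1\|_2$.
\item The union of two negligible sets is negligible.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) Apply Remark \ref{rules}(a) to the pairs $(x,x')$ and $([x,y]_{R'},x')$. Since $[[x,y]_{R'},x']_R=[x,x']_R$, both $w_x$ and $w_{[x,y]_{R'}}$ are cohomologous to $w_{[x,x']_R}$ on $\Omega\times X^3$. Now use Remark \ref{rules}(b).

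(2) Put $a=[x,y]_R$ and $b=[x',y]_D$. For fixed $\omega$, the point $a$ is a function of $x$ and $y|_R$, while $b$ is a function of $x'$ and $y|_D$. Since $R\cap D=\emptyset$, they are independent, and each has law $\mu$. Moreover $[a,b]_D=[x,y]_{R\cup D}$. So Remark \ref{rules}(a) applies.

(3) If $R$ and $R'$ are negligible, then $D=R'\setminus R$ is negligible by (1). By (2) and Remark \ref{rules}(b), so is $R\cup D$. \hfill$\blacksquare$

\begin{lemma}\label{cont}
For every $g\in\Gamma$ and $\varepsilon>0$ there is $\delta>0$ such that any two invariant random sets with $d(R\triangle R')<\delta$ satisfy
$$
\|w(g,[x,y]_R)-w(g,[x,y]_{R'})\|_2<\varepsilon.
$$
\end{lemma}

{\it Proof.} For a finite set $F\subset\Gamma$, let $f$ be the conditional expectation of $w(g,\cdot)$ with respect to the coordinates in $F$. It takes values in the unit ball of $N$. Choose $F$ such that $\|w(g,\cdot)-f\|_2<\varepsilon/3$. Both $[x,y]_R$ and $[x,y]_{R'}$ have law $\mu$, and they agree on $F$ outside a set of measure at most $|F|\,d(R\triangle R')$. So the norm in the statement is at most $2\varepsilon/3+2\sqrt{|F|\,d(R\triangle R')}$. \hfill$\blacksquare$

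\subsection{Countable unions}
For an invariant random set $R$, put
$$
\varepsilon(R)=\sum_{s\in S}\|w(s,[x,y]_R)-w(s,x)\|_2.
$$
Lemma \ref{cont}, with $R'=\emptyset$, shows that $\varepsilon(R)\to0$ as $d(R)\to0$.

\begin{lemma}\label{small}
If $R$ is negligible, then there is a map $V:\Omega\times X^2\to\V$ which carries $w_x$ to $w_{[x,y]_R}$ and satisfies $\|V-1\|_2\le2\kappa\,\varepsilon(R)$.
\end{lemma}

{\it Proof.} Let $U:\Omega\times X^2\to\V$ be any map carrying $w_x$ to $w_{[x,y]_R}$, that is,
$$
U(g\omega,gx,gy)=w(g,[x,y]_R)\,U(\omega,x,y)\,w(g,x)^{-1}.
$$
Since the metric is bi-invariant, we get for every $s\in S$ that
$$
\|U(s\omega,sx,sy)-w(s,x)U(\omega,x,y)w(s,x)^{-1}\|_2=\|w(s,[x,y]_R)-w(s,x)\|_2.
$$
We apply Lemma \ref{gap}(1), with $\Omega\times X$ in the role of $\Omega$, with $y$ as the Bernoulli variable and with $\alpha=\beta=w_x$. It shows that $U$ is within $\kappa\,\varepsilon(R)$ of a function of $(\omega,x)$. Consequently
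\begin{equation}\label{two}
\|U(\omega,x,y)-U(\omega,x,x')\|_2\le2\kappa\,\varepsilon(R),
\end{equation}
where the norm is taken over $\Omega\times X^3$.

Now put $a=[x,x']_R$ and $b=[x',x]_R$. By \eqref{swap}, the map $(\omega,x,y,x')\mapsto(\omega,a,y,b)$ is equivariant and measure preserving. We have
$$
[a,b]_R=x\qquad\text{and}\qquad [a,y]_R=[x,y]_R.
$$
By Remark \ref{rules}(a), the map $U(\omega,a,b)$ carries $w_a$ to $w_x$, and the map $U(\omega,a,y)$ carries $w_a$ to $w_{[x,y]_R}$. Hence
$$
V=U(\omega,a,y)\,U(\omega,a,b)^{-1}
$$
carries $w_x$ to $w_{[x,y]_R}$. By \eqref{two} we have $\|V-1\|_2=\|U(\omega,a,y)-U(\omega,a,b)\|_2\le2\kappa\,\varepsilon(R)$. Finally, $V$ does not depend on $x'$ by Remark \ref{rules}(b). \hfill$\blacksquare$

\begin{proposition}\label{union}
A countable union of negligible sets is negligible.
\end{proposition}

{\it Proof.} By Lemma \ref{ideal}(3), it is enough to treat an increasing sequence $R_1\subset R_2\subset\cdots$ of negligible sets with union $R$. Then $d(R\setminus R_n)\to0$. After passing to a subsequence, Lemma \ref{cont} allows us to assume that the sets $D_n=R_{n+1}\setminus R_n$ satisfy $\varepsilon(D_n)\le2^{-n}$.

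Each $D_n$ is negligible by Lemma \ref{ideal}(1). Lemma \ref{small} and Lemma \ref{ideal}(2) give maps $W_n:\Omega\times X^3\to\V$ such that $W_n$ carries $w_{[x,y]_{R_n}}$ to $w_{[x,y]_{R_{n+1}}}$ and $\|W_n-1\|_2\le2^{1-n}\kappa$. Let $U_1$ carry $w_x$ to $w_{[x,y]_{R_1}}$, and define $U_{n+1}=W_nU_n$. Then
\begin{equation}\label{limit}
U_n(g\omega,gx,gy,gx')\,w(g,x)=w(g,[x,y]_{R_n})\,U_n(\omega,x,y,x')
\end{equation}
for all $n$ and $g$.

Since $\|U_{n+1}-U_n\|_2\le2^{1-n}\kappa$, the sequence $U_n$ converges in $\|\cdot\|_2$ and almost everywhere to a map $U$. As $\V$ is complete, $U$ takes values in $\V$. By Lemma \ref{cont}, $w(g,[x,y]_{R_n})\to w(g,[x,y]_R)$ in $\|\cdot\|_2$. Passing to the limit in \eqref{limit}, we see that $U$ carries $w_x$ to $w_{[x,y]_R}$. By Remark \ref{rules}(b), $R$ is negligible. \hfill$\blacksquare$

\subsection{Resampling all coordinates}
The next statement is a variant of Popa's criterion \cite[Theorem 3.1]{Po05} (see also \cite{Fu06}) in which an auxiliary action is allowed. We include a proof.

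\begin{proposition}\label{full}
If the constant set $R(\omega)=\Gamma$ is negligible over some pmp action $\Gamma\car\Omega$, then $w$ untwists.
\end{proposition}

{\it Proof.} Let $U:\Omega\times X^2\to\V$ carry $w_x$ to $w_y$.

{\bf Step 1.} There is a map $\psi:\Omega\times X\to\V$ which carries $w(g,x)$ to a cocycle $\rho:\Gamma\times\Omega\to\V$.

The map $U(\omega,y,x')U(\omega,x,y)$ carries $w_x$ to $w_{x'}$. By Lemma \ref{gap}(2) it does not depend on $y$, so it equals $U'(\omega,x,x')$ for some map $U'$. By Fubini's theorem, we can fix a value of $x'$ for which this identity holds for a.e. $(\omega,x,y)$. We obtain maps $\varphi,\psi:\Omega\times X\to\V$ with $U(\omega,x,y)=\varphi(\omega,y)^{-1}\psi(\omega,x)$. The fact that $U$ carries $w_x$ to $w_y$ now reads
$$
\psi(g\omega,gx)w(g,x)\psi(\omega,x)^{-1}=\varphi(g\omega,gy)w(g,y)\varphi(\omega,y)^{-1}.
$$
The left hand side does not depend on $y$ and the right hand side does not depend on $x$. So both are equal to a cocycle $\rho(g,\omega)$.

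{\bf Step 2.} The cocycle $w$ untwists.

On $\Omega\times\Omega\times X$, the map $\psi(\omega,x)\psi(\omega',x)^{-1}$ carries $\rho(g,\omega')$ to $\rho(g,\omega)$. By Lemma \ref{gap}(2) it does not depend on $x$. Fixing a suitable $\omega'$, we get $\psi(\omega,x)=\chi(\omega)\psi_0(x)$ for measurable maps $\chi:\Omega\to\V$ and $\psi_0:X\to\V$. Therefore
$$
\psi_0(gx)w(g,x)\psi_0(x)^{-1}=\chi(g\omega)^{-1}\rho(g,\omega)\chi(\omega).
$$
Both sides must be essentially constant for every $g$. So $\psi_0$ carries $w$ to a homomorphism. \hfill$\blacksquare$

\section{Transfer of cocycles to arbitrary actions}\label{sectiontr}

We keep the notation $\Gamma$, $X$, $\V$ and $w$ of Section \ref{sectionres}. Let $\Gamma\car(Z,\zeta)$ be a pmp action. For a Borel set $A\subset Z$, put
$$
M_A(z)=\{g\in\Gamma\,|\,g^{-1}z\in A\}.
$$
Then $M_A(hz)=hM_A(z)$. So $(z,x,y)\mapsto[x,y]_{M_A(z)}$ is a factor map $Z\times X^2\to X$, and
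\begin{equation}\label{mask}
w^A(g,z,x,y)=w(g,[x,y]_{M_A(z)})
\end{equation}
is a cocycle for $\Gamma\car Z\times X^2$ with values in $\V$.

\begin{proposition}\label{transfer}
Let $\nu$ be a $\Gamma$-invariant probability measure on $\Omega=Z\times Z$. Assume that $w^A(g,z,x,y)$ and $w^A(g,z',x,y)$ are cohomologous as cocycles for $\Gamma\car(\Omega,\nu)\times X^2$. Then the invariant random set $R(z,z')=M_A(z)\triangle M_A(z')$ is negligible for $w$, and
$$
d(R)=\nu(\{(z,z')\,|\,1_A(z)\ne1_A(z')\}).
$$
\end{proposition}

{\it Proof.} The formula for the density holds because $e\in M_A(z)$ if and only if $z\in A$. Put $a=[x,y]_{M_A(z)}$ and $b=[y,x]_{M_A(z)}$. By \eqref{swap}, $(z,z',x,y)\mapsto(z,z',a,b)$ is an automorphism of the action on $\Omega\times X^2$.

For every $h\in\Gamma$, one of the coordinates $a_h,b_h$ is $x_h$ and the other is $y_h$. Replacing $M_A(z)$ by $M_A(z')$ reverses this choice exactly when $h\in R(z,z')$. Hence $[x,y]_{M_A(z')}=[a,b]_{R(z,z')}$. In the new variables, the hypothesis says that $w(g,a)$ and $w(g,[a,b]_R)$ are cohomologous. This is the definition of negligibility. \hfill$\blacksquare$

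\section{Proof of the main results}

\subsection{Proof of Theorem \ref{E}}
Let $R$ be negligible over $(\Omega,\nu)$, with $d(R)>0$. Over the diagonal action on $(\Omega,\nu)^{\mathbb N}$, consider the invariant random sets $R_n((\omega_i)_i)=R(\omega_n)$. Each of them is negligible, since negligibility passes to extensions of $\Omega$. By Proposition \ref{union}, so is $\bigcup_nR_n$.

A given $h\in\Gamma$ lies outside $R_1\cup\dots\cup R_n$ with probability $(1-d(R))^n$. So $\bigcup_nR_n=\Gamma$ almost surely, and $w$ untwists by Proposition \ref{full}. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{B}}
Let $\Gamma\car X$ be a Bernoulli action and let $w:\Gamma\times X\to\V$ be a cocycle which does not untwist, where $\V\subset\mathcal U(N)$ is a closed subgroup. The product $\V^{\mathbb N}$ is a closed subgroup of the unitary group of $\bigoplus_{n\ge1}N$, equipped with the trace $\sum_{n\ge 1}2^{-n}\tau$. Put
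$$
T=X^2\qquad\text{and}\qquad\mathcal W=(\V^{\mathbb N})_T\in\Ufin.
$$

Let $\Gamma\car(Z,\zeta)$ be an ergodic pmp action. Choose Borel sets $A_n\subset Z$, $n\ge1$, which separate the points of $Z$. Using \eqref{mask}, define the cocycle
$$
c=(w^{A_n})_{n\ge1}:\Gamma\times(Z\times T)\to\V^{\mathbb N}.
$$
We show that $\hat c:\Gamma\times Z\to\mathcal W$ has the required property. Suppose that $\hat c$ descends along $p:Z\to Z_0$. Let $\eta$, $k$, $\theta$ and $\Omega$ be as in Lemma \ref{absorb}, and let $\Delta\subset Z\times Z$ be the diagonal.

{\bf Claim.} We have $\eta(\Omega\setminus\Delta)=0$.

{\it Proof of the Claim.} Let $\nu$ be the normalized restriction of $\eta$ to $\Omega$. By Lemma \ref{absorb}(2), for every $n$ the cocycles $w^{A_n}(g,z,x,y)$ and $w^{A_n}(g,z',x,y)$ are cohomologous on $(\Omega,\nu)\times X^2$. By Proposition \ref{transfer}, the set $M_{A_n}(z)\triangle M_{A_n}(z')$ is negligible for $w$. Since $w$ does not untwist, Theorem \ref{E} forces its density to be zero. Thus $1_{A_n}(z)=1_{A_n}(z')$ for all $n$ and $\nu$-a.e. $(z,z')$. The sets $A_n$ separate points, so $z=z'$ for $\nu$-a.e. $(z,z')$. \hfill$\square$

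By the Claim, for a.e. $z_0\in Z_0$ and every $h\in\Gamma$, the square of the restriction of $\zeta_{z_0}$ to $k^{-1}(h)$ is concentrated on $\Delta$. So this restriction is a multiple of a point mass, possibly zero. Hence $\zeta_{z_0}$ is purely atomic. The function $z\mapsto\zeta_{p(z)}(\{z\})$ is therefore positive almost everywhere. It is $\Gamma$-invariant, so it is constant by ergodicity. This shows that $p$ is finite-to-one.

Assume now that $\Gamma$ is icc. By Lemma \ref{absorb}(1), $\theta_*\eta$ is a conjugation invariant probability measure on $\Gamma$, so it is the point mass at $e$. Thus $\eta(\Omega)=1$, and the Claim gives $\eta(\Delta)=1$. So almost every $\zeta_{z_0}$ is a point mass, which means that $p$ is an isomorphism. \hfill$\blacksquare$

\begin{remark}\label{fixed}
The argument also gives a statement for a fixed target $\V\in\Ufin$, such as a countable group. Suppose that $w:\Gamma\times X\to\V$ does not untwist, and let $A\subset Z$ satisfy $0<\zeta(A)<1$. Then the $\V$-valued cocycle $w^A$ on $Z\times X^2$ does not descend to $X^2$. Otherwise Proposition \ref{transfer} would apply with $\nu=\zeta\times\zeta$. It would give a negligible set of density $2\zeta(A)(1-\zeta(A))>0$, contradicting Theorem \ref{E}.
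\end{remark}

\subsection{Proof of Theorem \ref{A}}
The implication (1)$\Rightarrow$(2) is trivial. Bernoulli actions of infinite groups with non-trivial base are free and ergodic, so (2)$\Rightarrow$(3). A free pmp action of an infinite group takes place on a non-atomic space, so its map to the one point factor is not finite-to-one. This gives (3)$\Rightarrow$(4). Finally, if (1) fails, then Theorem \ref{B} shows that (4) fails. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{C}}
A group with $\beta_1^{(2)}(\Gamma)>0$ is non-amenable. By \cite[Corollary 0.2]{PS09} it satisfies the hypothesis of Theorem \ref{B}. A factor map from a non-atomic space to a finite space is never finite-to-one. So the cocycle given by Theorem \ref{B} descends to no finite factor. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{D}}
Bowen and Tucker-Drob proved in \cite[Theorem 0.2]{BTD18} that the following property of a countable group is invariant under measure equivalence:
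\begin{itemize}
\item[$(*)$] for every pmp action on a space $T$ and every Bernoulli action on a space $X$, each cocycle for the action on $X\times T$ with values in a group from $\Ufin$ descends to $T$.
\end{itemize}
We check that $\Gamma$ satisfies $(*)$. Let $c:\Gamma\times(X\times T)\to\V$ be a cocycle with $\V\in\Ufin$. By Theorem \ref{A}, the cocycle $\hat c:\Gamma\times X\to\V_T$ untwists. Apply Lemma \ref{absorb} with $Z=X$ and $Z_0$ a point. The set $\Omega\subset X\times X$ is invariant and has positive measure, so it is conull by ergodicity. Hence $k$ is constant, and $c$ descends to $T$ by Lemma \ref{absorb}(3).

It follows that $\Lambda$ satisfies $(*)$. Taking $T$ to be a point, we see that all Bernoulli actions of $\Lambda$ are $\Ufin$-cocycle superrigid. This proves the first assertion.

Now let $\Lambda$ be icc and let $\Lambda\car X$ be a Bernoulli action with non-trivial base. Being measure equivalent to $\Gamma$, the group $\Lambda$ is non-amenable. Zhao proved that for every non-amenable countable group $\Lambda$, the algebra $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Lambda$ up to unitary conjugacy \cite[Main Theorem]{Zh26}. By Singer's theorem \cite{Si55}, every free ergodic pmp action with the same crossed product is therefore orbit equivalent to $\Lambda\car X$. By \cite[Theorem 5.6]{Po05}, a free weakly mixing action of an icc group whose cocycles into countable groups all untwist is conjugate to every free ergodic pmp action orbit equivalent to it. So $\Lambda\car X$ is W$^*$-superrigid. \hfill$\blacksquare$

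\end{document}
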